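\documentclass[11pt]{article}
\usepackage{times,amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{observation}{Observation}

\newcommand{\opt}{\mathsf{opt}}
\newcommand{\pin}{\mathsf{pin}}
\newcommand{\pre}{\mathsf{pre}}
\newcommand{\size}{\mathsf{size}}
\newcommand{\prob}[1]{{\small\sc #1}}
\newcommand{\tab}{\hspace*{1.2em}}
\newcommand{\algbox}[3]{\par\medskip\noindent\fbox{\begin{minipage}{0.97\textwidth}
{\bf #1}\hfill\fbox{\small\sc Alg.\,#2}
\begin{enumerate}\setlength{\itemsep}{0pt}\setlength{\parskip}{1pt}#3\end{enumerate}
\end{minipage}}\par\medskip}

\begin{document}
\title{Randomized $O(\log\log k)$-Competitive Algorithm for\\
Reordering Buffer Management with Arbitrary Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper gives a randomized $O(\log\log k)$-competitive online algorithm for reordering buffer management with buffer size $k$ and arbitrary color weights. The ratio is optimal up to a constant factor. The best previous randomized ratio was $O((\log\log k\gamma)^2)$, where $\gamma$ is the largest weight divided by the smallest. The algorithm applies a greedy covering rule on a logarithmic scale. The same method gives an optimal $O(\log k)$ ratio for block-aware caching with eviction costs, improving on $O(\log^2 k)$.
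\end{abstract}

\section{Introduction and summary}

In many online problems, jobs of several kinds compete for limited space, and a fixed charge clears out the jobs of one kind. Randomization often helps a great deal when the charges are equal. Does it help as much when they are not? Can a greedy covering rule reach the optimal randomized ratio? We answer both questions positively for reordering buffers and for a related caching problem.

Throughout, $\log$ has base 2, and $\opt$ denotes both an optimal offline solution and its cost. A randomized algorithm is {\em $r$-competitive} if its expected cost is at most $r\cdot\opt$ on every input fixed in advance.

\begin{definition}[\bf Reordering Buffer Management]\label{def:rbm}
An instance consists of an integer capacity $k\ge1$, a weight $w_c>0$ for each color $c$, and a sequence of colored items.
\begin{itemize}
\item At each time $t=1,\ldots,T$, one item enters the buffer.
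\item The algorithm has a {\em current color} (initially none). Items of that color leave the buffer at once. After each arrival the algorithm may {\em switch} colors any number of times, paying $w_c$ for a switch to $c$.
\item At most $k$ items may remain at the end of each time. After time $T$, further switches must empty the buffer.
\end{itemize}
The problem is to minimize the total cost of the switches.\footnote{This is the usual problem with a buffer of size $k+1$; see the Appendix.}
\end{definition}

For intuition, think of cars waiting in a small lot in front of a paint shop, where setting up paint $c$ costs $w_c$. A switch has two benefits. It clears the waiting cars of one color, and it lets later cars of that color pass for free until the lot fills with other cars.

\paragraph{An optimal algorithm for Reordering Buffer Management (Section~\ref{sec:rbm}).}
The main result is a polynomial-time $O(\log\log k)$-competitive algorithm for arbitrary weights. Adamaszek, Czumaj, Englert and R\"acke proved that every randomized algorithm has ratio $\Omega(\log\log k)$, even for equal weights \cite{ACER11}. So the optimal ratio is $\Theta(\log\log k)$. The constant in our bound is large, and we have not tried to reduce it.

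The starting point is the greedy covering algorithm of Koufogiannakis and Young \cite{KY13}. Given a violated constraint on $\Delta$ variables, it spends the same amount on each variable. Its randomized form, which extends a rule of Pitt \cite{Pitt85}, increments one variable, chosen with probability inversely proportional to the cost of the increment. The ratio $\Delta$ follows by tracking the {\em residual cost} of $\opt$, that is, what it would still cost to raise the current solution up to $\opt$.

A buffer constraint has on the order of $k$ variables, so this rule alone is too weak. Our algorithm is roughly as follows.
\begin{quote}
{\em Measure the probability of clearing a color in tokens, each worth $1/N$, where $N\approx\log k$. While the tokens do not guarantee enough space, add one by the greedy rule, pricing each variable by the logarithm of its token count. When a color has $N$ tokens, switch to it with certainty, and stay on it for as long as the tokens held just before the switch allow.}
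\end{quote}
On the logarithmic scale, a bounded weighted count takes the place of $\Delta$, and one operation of $\opt$ on color $c$ has residual cost $O(w_c\log N)$.

The main difficulty is that $\opt$ discards items of its current color for free, so the residual cost can be replenished while $\opt$ pays nothing. Lemma~\ref{lem:special} shows that, with the stated rule for staying on a color, this matters at most eight times for each switch of $\opt$.

\begin{figure}[t]
\centering\small
\begin{tabular}{|llll|}\hline
problem & competitive ratio & algorithm & where\\ \hline
reordering, equal weights & $O(\log^2k)$ & deterministic & \cite{RSW02}\\
reordering, any weights & $O(\log k)$; $O(\log k/\log\log k)$ & deterministic & \cite{EW05}; \cite{AR10}\\
reordering, equal weights & $O(\sqrt{\log k})$ & deterministic & \cite{ACER11}\\
reordering, equal weights & $\Omega(\log\log k)$; $O(\log\log k)$ & randomized & \cite{ACER11}; \cite{AR13}\\
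reordering, any weights & $O((\log\log k\gamma)^2)$ & randomized & \cite{AIMR15}\\
block-aware caching & $O(\log^2k)$ & randomized & \cite{CLNT22}\\ \hline\hline
reordering, any weights & $O(\log\log k)$, optimal & randomized & our \S\ref{sec:rbm}\\
block-aware caching & $O(\log k)$, optimal & randomized & our \S\ref{sec:block}\\ \hline
\end{tabular}
\caption{Previous and new bounds. Here $\gamma=\max_c w_c/\min_c w_c$.}\label{fig:results}
\end{figure}

\paragraph{Related work: reordering buffers (top half of Fig.~\ref{fig:results}).}
R\"acke, Sohler and Westermann introduced the problem in 2002 \cite{RSW02}. Englert and Westermann treated arbitrary weights \cite{EW05}. After the improvements in \cite{AR10,ACER11}, Avigdor-Elgrabli and Rabani settled the randomized ratio for equal weights in 2013 \cite{AR13}. The closest earlier result is the $O((\log\log k\gamma)^2)$ bound of Avigdor-Elgrabli, Im, Moseley and Rabani \cite{AIMR15}. It left open whether the square and the dependence on $\gamma$ are needed. To our knowledge, no $o(\sqrt{\log k})$ ratio independent of $\gamma$ was known. Offline, Im and Moseley give an $O(\log\log\log k\gamma)$-approximation \cite{IM15}. A variant without a current color is studied in \cite{ACER12b}.

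\paragraph{Block-aware caching (Section~\ref{sec:block}).}
In this problem pages are grouped into blocks, and evicting several pages of a block together costs the same as evicting one. Coester, Levin, Naor and Talmon \cite{CLNT22} gave an $O(\log k)$-competitive fractional algorithm and, for polynomially bounded costs, an $O(\log^2k)$-competitive randomized one. We obtain $O(\log k)$ for arbitrary costs and page sizes, matching the lower bound for paging \cite{Fiat91}. (Weighted paging with delay, a different extension of paging, was also recently shown to have ratio $O(\log k)$ \cite{BDT26,NT26}.)

\paragraph{Related work: techniques used here.}
Raising a variable at a rate proportional to its value is the multiplicative update of online primal-dual algorithms \cite{BN09,BBN12a}. Truncated coefficients come from the knapsack-cover inequalities \cite{Carr00}. That $\opt$ can give up about $k/\log k$ buffer slots at a constant-factor cost is an idea from \cite{ACER11}, also used in \cite{AR13}; our batch marks are a fractional version of it. The rounding in Section~\ref{sec:round} keeps an explicit distribution over solutions, as in \cite{BBK99}, and rebalances it by cost and size classes, as in \cite{BBN12a,BBN12b,ACER12a}. All upper bounds below are proved in full.

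\paragraph{Organization.}
Section~\ref{sec:rbm} presents Alg.~1 and proves its ratio, assuming a rounding lemma. Section~\ref{sec:round} proves that lemma. Section~\ref{sec:block} treats block-aware caching.

\section{Greedy Algorithm for Reordering Buffer Management (Alg.~1)}\label{sec:rbm}

We begin with the greedy step in isolation. Suppose that variable $v$ has value $u_v$ and nominal cost $w_v\ln u_v$. An increment then has nominal cost about $w_v/u_v$, so the rule of \cite{KY13} picks $v$ with probability proportional to $u_v/w_v$. The residual cost of reaching a target value $M_v$ is $w_v\ln(M_v/u_v)$. The next lemma also allows each variable a coefficient $a_v$ in the violated constraint.

\begin{lemma}[\bf greedy step]\label{lem:step}
For each $v$ in a finite nonempty set, let $w_v,a_v,M_v>0$, $u_v\ge1$ and $y_v\ge0$. Choose one $v$ with probability proportional to $u_va_v/w_v$, pay $w_v$, and increase $u_v$ by 1, without decreasing any other $u_{v'}$. Suppose that
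\[\textstyle \sum_v u_va_v~\le~\alpha\sum_v y_va_v .\]
Then the expected payment is at most $2\alpha$ times the expected decrease in $\Phi=\sum_v y_vw_v\ln(M_v/u_v)$.
\end{lemma}
\begin{proof}
Let $Z=\sum_v u_va_v/w_v$. The expected payment is $\sum_v u_va_v/Z$. Choosing $v$ lowers $\Phi$ by at least $y_vw_v\ln(1+1/u_v)\ge y_vw_v/(2u_v)$. So the expected decrease is at least $\sum_v y_va_v/(2Z)$.
\end{proof}

We use the lemma as follows. Consider a process with a bounded number of such steps, all with the same $\alpha$. Suppose that $\Phi$ starts at 0, is never negative, and increases between steps by at most $I$ in total. Summing over the steps shows that the expected total payment is at most $2\alpha I$.

\subsection{Tokens and the algorithm}

The algorithm simulates $N$ solutions, called {\em copies}, and follows one chosen uniformly at random. A token represents the clearing of some items in one copy.

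\begin{definition}[\bf tokens]\label{def:tokens}
A {\em token} has a color $c$, a {\em price} $w_c$, and a {\em size} in $\{1,2,4,\ldots\}$. Every token set $X$ considered has at most $N$ tokens of each color. For $a\in\{1,2\}$, define
\[R_a(X)~=~\frac1{4N}\,\big(\mbox{least total size that remains after deleting at most $aN$ tokens from $X$}\big).\]
\end{definition}

\begin{observation}\label{obs:R}
Let $X'$ be $X$ without its tokens of one color, each of which has size at most $m$.
\begin{enumerate}\setlength{\itemsep}{0pt}
\item[(a)] Adding a token does not decrease $R_a$, and $R_2(X)\le R_1(X)$.
\item[(b)] $R_1(X')\ge R_2(X)$.
\item[(c)] $R_2(X')\ge R_2(X)-m/4$.
\item[(d)] If $\tau\ge R_a(X)$, then $\sum_{z\in X}\min(\size(z),\tau)\le(a+4)N\tau$.
\end{enumerate}
\end{observation}
\begin{proof}
Part (a) is immediate. For (b), deleting at most $N$ tokens from $X'$ amounts to deleting at most $2N$ from $X$. For (c), the tokens in $X\setminus X'$ have total size at most $Nm$. For (d), the deleted tokens contribute at most $aN\tau$, and the others at most $4NR_a(X)$.
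\end{proof}

The next lemma, proved in Section~\ref{sec:round}, says that $R_1(X)$ is an amount of space that can be freed in every copy at once.

\begin{lemma}[\bf rounding]\label{lem:round}
As tokens are inserted into and deleted from $X$, one can maintain, online and in polynomial time, a subset of $X$ {\em held} by each of the $N$ copies, with the following properties.
\begin{enumerate}\setlength{\itemsep}{0pt}
\item[(a)] For each copy, the sum over all colors of the largest size it holds of that color is at least $R_1(X)$.
\item[(b)] When a token of price $w$ is inserted or deleted, the tokens newly handed to copies have total price at most $25w$ (a token is counted each time it is handed over).
\end{enumerate}
\end{lemma}

For the rest of this section, let
\[N=\max\{4,\lfloor\log k\rfloor+1\},\qquad \delta=k/N.\]
The algorithm keeps a {\em pool} $P$ of items, which contains the buffer of every copy. Let $m_c$ be the number of pool items of color $c$. There is a variable $(c,j)$ for each integer $j\ge0$ with $2^j\le m_c$. It stands for the oldest $2^j$ pool items of color $c$, and we say that it has size $2^j$. Let $x_{cj}$ be the number of tokens on $(c,j)$; they have color $c$ and size $2^j$. Define
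\[\textstyle u_{cj}~=~1+\sum_{i\le j}4^{\,i-j}\,x_{ci}.\]
The terms with $i<j$ let a newly created variable inherit part of the value of the smaller ones.

\algbox{Greedy algorithm for Reordering Buffer Management}{1}{
\item Start with $P=X=\emptyset$, $\rho=0$ and $\pin=\mbox{none}$. Follow a uniformly random copy.
\item Maintain the held tokens by Lemma~\ref{lem:round}. A copy that is handed a token switches to its color.
\item When an item arrives, add it to $P$ unless its color is $\pin$. Then, while $|P|>k+\rho$, do a {\bf step}:
\item \tab Let $\pin\leftarrow\mbox{none}$ and $\tau\leftarrow R_2(X)+\delta$.
\item \tab Add a token to a variable $(c,j)$ chosen with probability proportional to $u_{cj}\min(2^j,\tau)/w_c$.
\item \tab Let $\rho\leftarrow R_2(X)$.
\item \tab If color $c$ now has $N$ tokens, {\bf purge} $c$: delete its tokens from $X$ and its items from $P$,\\
\tab then switch every copy to $c$ and let $\pin\leftarrow c$. \hfill{\em ($\rho$ is not recomputed)}
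\item After the last item, each copy switches to each color left in its buffer.
}

The evolution of $P$ and $X$ does not depend on which copy is followed. Each color gets at most $N$ tokens between purges, and only while it has pool items. So there are at most $NT$ steps. Let $A$ be the total price of all tokens added.

\begin{lemma}[\bf feasibility and cost]\label{lem:feas}
Every copy is a feasible solution, and the average cost of the copies is at most $51A/N+\opt$. Also, $|P|\le2k$ always, and $|P|>k+R_2(X)$ at the start of each step.
\end{lemma}
\begin{proof}
By Observation~\ref{obs:R}(a,b), between steps we have $R_2(X)\le\rho\le R_1(X)$. The first inequality gives the last claim of the lemma.

While $\pin=c$, every copy has current color $c$. So an item that bypasses the pool leaves every buffer at once. Purged items also leave every buffer. Thus each buffer is a subset of $P$.

A copy holding a token on $(c,j)$ has switched to $c$ since that variable was created. So the $2^j$ items that the variable stands for are not in its buffer. By Lemma~\ref{lem:round}(a), at the end of each time its buffer has at most $|P|-R_1(X)\le|P|-\rho\le k$ items.

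The tokens have total size at most $N|P|$, so Line 6 sets $\rho\le|P|/4$. If $|P|\le2k$ has held so far, then $\rho\le k/2$, and after the next arrival $|P|\le\lfloor 3k/2\rfloor+1\le2k$.

Each token is inserted once and deleted at most once. So the switches in Line 2 cost at most $50A$ over all copies. A purge of $c$ costs $Nw_c$ over all copies, which is the price of the tokens it deletes. Line 8 costs each copy at most $\opt$, since $\opt$ pays for every color that occurs.
\end{proof}

It remains to show that $E[A]=O(N\log N)\cdot\opt$.

\subsection{The current color of the optimal solution}

Fix $\opt$. For the analysis, order the events at each time as follows. First the item arrives and is added to $P$ if appropriate. Then $\opt$ makes its switches. Then Alg.~1 does its steps. A {\em run} is the period from one switch of $\opt$ to its next. Every step lies in some run, since $|P|\le k$ before $\opt$ first switches.

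Consider the start of a step in a run of color $c^*$. Write $R=R_2(X)$ and $\tau=R+\delta$. Split the pool into three parts:
\begin{itemize}\setlength{\itemsep}{0pt}
\item the $m$ items of color $c^*$ (none of these is in the buffer of $\opt$);
\item the $h$ items that are in the buffer of $\opt$;
\item the $S$ remaining items, which $\opt$ removed in earlier runs, and which we call {\em stale}.
\end{itemize}
By Lemma~\ref{lem:feas}, $m+h+S>k+R$. Clearly $h\le k$.

\begin{definition}[\bf special steps]
The step is {\em ordinary} if $S\ge\tau/4$, or if $R<\delta$ and $h\ge3k/4$. Otherwise it is {\em special}. A special step has {\em type I} if $R\ge\delta$, and {\em type II} if $R<\delta$. Cut the sequence of steps in a run after each purge of $c^*$, and call the nonempty pieces {\em episodes}.
\end{definition}

Ordinary steps will be charged to the earlier and later switches of $\opt$. Special steps must be charged to the current run, and a purge of $c^*$ erases the progress that they make. The next lemma limits how often that can happen.

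\begin{lemma}[\bf special steps]\label{lem:special}
In every special step $m>\tau/4$. In every run, at most eight episodes contain special steps.
\end{lemma}
\begin{proof}
In a step of type I we have $\tau\le2R$, so $S<\tau/4\le R/2$. Hence $m>R-S>R/2\ge\tau/4$.

In a step of type II we have $\tau<2\delta$, so $S<\delta/2\le k/8$. Also $h<3k/4$, so $h+S<7k/8$. Hence $m>k/8\ge\delta/2>\tau/4$.

Now fix a run that contains steps. Let $t_1$ be the last time at whose end the run is still in progress. At any moment from the start of the run through time $t_1$, define
\begin{itemize}\setlength{\itemsep}{0pt}
\item $q$, the number of pool items whose color is not $c^*$;
\item $F$, the number of items whose color is not $c^*$ and that have yet to arrive by time $t_1$;
\item $Y=q+F-k$.
\end{itemize}
At the start of a step, the $h$ items and the $F$ items will all be in the buffer of $\opt$ at the end of time $t_1$. So $h+F\le k$. Since $q=h+S$, this gives $Y\le S$.

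Suppose that an episode other than the last contains a special step $\sigma$. The episode ends with a purge of $c^*$. Let $\sigma'$ be the next step after that purge; it is in the same run. From the purge until $\sigma'$ we have $\pin=c^*$, so no item of color $c^*$ enters the pool. Therefore, at the start of $\sigma'$,
\begin{equation}\label{eq:unpin}
q~=~|P|~>~k+\rho,
\end{equation}
where $\rho$ is the value of $R_2(X)$ just before the purge.

\begin{description}
\item[Case 1 -- $\sigma$ has type I.]
At the start of $\sigma$ we have $Y\le S<R_2(X)$. The inequality $Y\le R_2(X)$ then persists until just before the purge of $c^*$, by the following three facts.
\begin{enumerate}\setlength{\itemsep}{0pt}
\item[(i)] An arrival does not increase $Y$ and does not change $X$.
\item[(ii)] Adding a token does not change $Y$ and does not decrease $R_2(X)$.
\item[(iii)] Purging a color $c\ne c^*$ lowers $Y$ by $m_c$, and lowers $R_2(X)$ by at most $m_c/4$ (Observation~\ref{obs:R}(c)).
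\end{enumerate}
So $Y\le\rho$ when $c^*$ is purged. That purge does not change $Y$, and by (i) we still have $Y\le\rho$ at the start of $\sigma'$. Then $q-k\le Y\le\rho$, contradicting (\ref{eq:unpin}). So this case cannot occur.

\item[Case 2 -- $\sigma$ has type II.]
Then $q<7k/8$ at the start of $\sigma$. By (\ref{eq:unpin}), more than $k/8$ items with colors other than $c^*$ arrive between $\sigma$ and $\sigma'$.
\end{description}
The intervals in Case 2 are disjoint for different episodes. The items counted there are all in the buffer of $\opt$ at the end of time $t_1$, so there are at most $k$ of them. Thus Case 2 applies to at most seven episodes. With the last episode, the total is at most eight.
\end{proof}

\subsection{The residual cost}

We describe the target of the greedy steps by weighted marks on the variables. Marks exist only in the analysis.

\begin{definition}[\bf marks]
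To {\em mark} color $c$ with weight $y$ is to put a mark of weight $y$ on its largest variable, $(c,\lfloor\log m_c\rfloor)$. Nothing happens if $m_c=0$. The marks of a color vanish when it is purged. There are three kinds.
\begin{itemize}
\item {\em End marks.} When $\opt$ ends a run of color $c$, mark $c$ with weight 1.
\item {\em Batch marks.} Let $b_c$ be the number of items of color $c$ in the buffer of $\opt$ after its switches at the current time. When $b_c$ equals $2^j$ for the first time since $\opt$ last switched to $c$ (or since the start), mark $c$ with weight $1/N+2^j/k$.
\item {\em Moving marks.} Just before the first special step of an episode, mark $c^*$ with weight 1. This mark moves up to each new variable of that color when the variable is created.
\end{itemize}
Let $y_{cj}$ be the total weight of the marks on $(c,j)$. The {\em residual cost} is
\[\Phi~=~\sum_{(c,j)} y_{cj}\,w_c\,\ln\frac{N+1}{u_{cj}}.\]
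\end{definition}
Since $1\le u_{cj}\le N+1$, every term of $\Phi$ is non-negative.

\begin{lemma}[\bf progress]\label{lem:progress}
At the start of every step,
\[\sum_{(c,j)} u_{cj}\min(2^j,\tau)~\le~16N\tau
\qquad\mbox{and}\qquad
\sum_{(c,j)} y_{cj}\min(2^j,\tau)~\ge~\tau/16 .\]
\end{lemma}
\begin{proof}
For $j\ge i$ we have $4^{i-j}\min(2^j,\tau)\le2^{i-j}\min(2^i,\tau)$. So, by Observation~\ref{obs:R}(d), the first sum is at most
\[\textstyle 2|P|+2\sum_{(c,i)}x_{ci}\min(2^i,\tau)~\le~4k+12N\tau~\le~16N\tau,\]
where the last inequality uses $k=N\delta\le N\tau$. For the second sum there are three cases.

\begin{description}
\item[Case 1 -- $S\ge\tau/4$.]
Suppose that color $c$ has $s_c>0$ stale items. They were all in the pool when the last run of color $c$ ended, and $c$ has not been purged since. So the end mark of that run lies on a variable of size at least $s_c/2$. The sum is therefore at least
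\[\textstyle\sum_c\min(s_c/2,\tau)~\ge~\min(S/2,\tau)~\ge~\tau/8.\]

\item[Case 2 -- $R<\delta$ and $h\ge3k/4$.]
Let $h_c$ of the $h$ items have color $c$, and let $g_c=(h_c-b_c/2)/2$. Consider a color with $g_c>0$, and let $j=\lfloor\log b_c\rfloor$. Fewer than $b_c/2$ of its items have arrived since $b_c$ reached $2^j$. So at least $2g_c$ of the present pool items of color $c$ were in the pool at that moment.

It follows that the batch mark made at that moment still exists, and lies on a variable of size at least $g_c$. Its contribution to the sum is at least
\[(1/N+2^j/k)\min(g_c,\delta)~\ge~g_c/N.\]
This inequality is clear if $g_c\le\delta$. Otherwise it follows from $(2^j/k)\delta=2^j/N$ and $g_c\le b_c/4<2^j$. Since $\sum_c b_c\le k$, the whole sum is at least
\[\textstyle\sum_c g_c/N~\ge~(h-k/2)/(2N)~\ge~\delta/8~\ge~\tau/16.\]

\item[Case 3 -- the step is special.]
The moving mark of the episode lies on a variable of size at least $m/2$. By Lemma~\ref{lem:special}, this is at least $\tau/8$.\qedhere
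\end{description}
\end{proof}

\begin{theorem}[\bf correctness of Alg.~1]\label{thm:rbm}
For \prob{Reordering Buffer Management} with arbitrary weights, Alg.~1 is $O(\log\log k)$-competitive.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:progress}, Lemma~\ref{lem:step} applies to every step with $\alpha=256N$. Purges do not increase $\Phi$. So $\Phi$ increases only when a mark is placed or moved. We charge these increases to the switches of $\opt$. Consider one switch, to color $c$.

Charge to it the end mark of the run that it starts, and the batch marks for the items that it removes from the buffer. (Every batch mark is charged, because $\opt$ eventually empties its buffer.) These marks have total weight at most
\[\textstyle 1+\sum_{j=0}^{\lfloor\log k\rfloor}(1/N+2^j/k)~\le~4.\]
So they add at most $4w_c\ln(N+1)$ to $\Phi$.

Also charge to it the moving marks placed during its run. By Lemma~\ref{lem:special} there are at most eight, and each starts on a variable of size more than $\delta/8$. Sizes never exceed $2k$, so each mark moves at most $\log(16N)$ times. When variable $(c,j+1)$ is created, $u_{c,j+1}\ge u_{cj}/4$. So a move adds at most $w_c\ln4$. In all, one moving mark adds at most $w_c\ln(N+1)+2w_c\ln(16N)\le3w_c\ln(16N)$.

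Thus, in every outcome, the increases in $\Phi$ total at most $28\ln(16N)\cdot\opt$. It follows that
\[E[A]~\le~512N\cdot28\ln(16N)\cdot\opt.\]
By Lemma~\ref{lem:feas}, the expected cost is at most $51E[A]/N+\opt=O(\log N)\cdot\opt$.
\end{proof}

\section{Rounding Tokens to $N$ Solutions}\label{sec:round}

This section proves Lemma~\ref{lem:round}. We keep two separate assignments of tokens to copies, and a copy holds the tokens it receives in either one. The first assignment spreads the tokens of each size evenly. The second gives every copy one large token.

The {\em tier} of a token of price $w$ is $\lfloor\log_4w\rfloor$. After a token of tier $\ell_0$ is inserted or deleted, both assignments are repaired one tier at a time, from $\ell_0$ downward. The repair at tier $\ell$ hands over only tokens of tier $\ell$. Let $n_\ell$ be their number.

\begin{lemma}[\bf even assignment]\label{lem:even}
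Consider the tokens of one size. They can be kept assigned to copies so that no copy has two of the same color, and the numbers assigned to any two copies differ by at most one. An update of price $w$ hands over tokens of total price at most $17w$.
\end{lemma}
\begin{proof}
Let $f^\ell_i$ be the number of tokens of tier at least $\ell$ assigned to copy $i$. We maintain the stronger invariant that, for every $\ell$, the numbers $f^\ell_1,\ldots,f^\ell_N$ differ by at most one. An inserted token is first given to a copy that has none of its color. Such a copy exists, since at most $N-1$ other tokens have that color.

Suppose that the invariant holds above tier $\ell\le\ell_0$. Let $i$ maximize $f^\ell_i$, and let $i'$ minimize it. If $f^\ell_i-f^\ell_{i'}\ge2$, then $i$ has more tokens of tier exactly $\ell$ than $i'$ has. The tier of a token is determined by its color, so one of these tokens has a color that $i'$ lacks. Transfer it to $i'$. Repeat until the invariant holds at tier $\ell$.

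To count the transfers, note that the update changed $\sum_i f^\ell_i$ by one. Choose an integer $q$ such that the old and new sums both lie in $[qN,(q+1)N]$. Let $d$ be the sum, over $i$, of the distance from $f^\ell_i$ to $\{q,q+1\}$.

Before the update, $d=0$. The update raises $d$ by at most 1, and each transfer at a higher tier raises it by at most 2. In a transfer at tier $\ell$ we have $f^\ell_i\ge q+1$ and $f^\ell_{i'}\le q$, and one of the two lies outside $\{q,q+1\}$. So that transfer lowers $d$ by at least 1.

Hence $n_\ell\le1+2\sum_{\ell'>\ell}n_{\ell'}$, and by induction $n_{\ell_0-r}\le3^r$. The total price is at most $w+\sum_{r\ge0}3^r4^{\ell_0-r+1}\le17w$.
\end{proof}

\begin{lemma}[\bf top assignment]\label{lem:top}
Tokens can be kept assigned to copies so that, whenever $|X|\ge N$, each copy has one of the $N$ largest tokens. An update of price $w$ hands over tokens of total price at most $8w$.
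\end{lemma}
\begin{proof}
Order the tokens by size, breaking ties by insertion time. Let $T_\ell$ contain the $N$ largest tokens of tier at least $\ell$, or all of them if there are fewer. Members of $T_\ell$ of tier above $\ell$ also belong to $T_{\ell+1}$. A token of tier $\ell$ will be assigned exactly when it is in $T_\ell$. We maintain the invariant that the members of each $T_\ell$ are assigned to distinct copies. For the lowest tier present, this is the property required.

The update does not change $T_\ell$ for $\ell>\ell_0$. Each other $T_\ell$ gains at most one new member. Suppose that the invariant has been restored above tier $\ell$, so that the higher-tier members of $T_\ell$ have distinct copies. An old member of tier $\ell$ keeps its copy, unless a higher-tier member now has that copy. Give the remaining members of tier $\ell$ distinct unused copies. This is possible because $|T_\ell|\le N$.

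A member that displaces an old member is either new to $T_\ell$ or was handed over earlier in this update. It displaces at most one member. Hence $n_\ell\le1+\sum_{\ell'>\ell}n_{\ell'}$, and by induction $n_{\ell_0-r}\le2^r$. The total price is at most $\sum_{r\ge0}2^r4^{\ell_0-r+1}\le8w$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
Apply Lemma~\ref{lem:even} to each size separately, and Lemma~\ref{lem:top} to all of $X$. Part (b) follows. The repairs take polynomial time, since tiers without tokens can be skipped.

For part (a), assume $|X|\ge N$, as otherwise $R_1(X)=0$. Fix a copy, and let $g$ be the sum in part (a). Let $s$ be the size of the $N$th largest token. By Lemma~\ref{lem:top}, $g\ge s$.

Let $K_j$ be the number of tokens of size $2^j$. The even assignments give the copy at least $K_j/N-1$ of them. The sizes it gets in this way for any one color are distinct powers of two, so they sum to at most twice their maximum. Also, the tokens other than the $N$ largest all have size at most $s$. Therefore
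\[2g~\ge~\sum_{j:\,2^j\le s}(K_j/N-1)\,2^j~\ge~4R_1(X)-2s.\]
With $g\ge s$, this gives $g\ge R_1(X)$.
\end{proof}

\section{Block-Aware Caching (Alg.~2)}\label{sec:block}

\begin{definition}[\bf Block-Aware Caching with eviction costs]
The cache has integer capacity $k$ and starts empty. Pages have sizes in $[1,k]$ and are partitioned into blocks, where block $c$ has cost $w_c>0$. At each time one page is requested. By the end of that time, the cache must contain the page and have total size at most $k$. Fetching is free. At each time, the algorithm pays $w_c$ for every block $c$ from which it evicts any pages.
\end{definition}

Blocks play the role of colors, and there is no current color. The new difficulty is that evicted pages can be requested again, so the space freed by a token shrinks. It can halve about $\log k$ times, and rounding the token again each time would lose a second logarithmic factor. To avoid this, we discard half of the affected tokens whenever their size drops. The rounding cost becomes a geometric series, while the residual cost of $\opt$ gains only an additive logarithm.

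Let $N=3k$. The pool $P$ is now a set of pages, and the pool pages of each block are ordered by the time of their last request. For $p\in P$, let $\pre(p)$ contain $p$ and the earlier pool pages of its block. Let $s_p$ be the largest power of two that is at most $\size(\pre(p))$. Page $p$ carries $x_p$ tokens of size $s_p$.

When a pool page $r$ is requested, it moves to the end of its block's order. Each pool page of that block other than $r$ is its own {\em heir}. The heir of $r$ is its former predecessor, if it had one. Thus the new prefix of the heir of $p$ is the old set $\pre(p)\setminus\{r\}$.

\algbox{Greedy algorithm for Block-Aware Caching}{2}{
\item Start with $P=X=\emptyset$. Maintain held tokens by Lemma~\ref{lem:round}. Follow a uniformly random copy.
\item On a request to page $r$, put $r$ last in the pool order of its block, with no tokens. If $r$ was already in $P$, treat the former tokens of each pool page $p$ of that block as follows.\\
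\tab If $p$ has no heir, delete them.\\
\tab If the heir's new value of $s$ equals the old $s_p$, pass them to the heir.\\
\tab Otherwise delete them, and insert $\lfloor x_p/2\rfloor$ tokens of the new size on the heir.
\item While $D=\size(P)-k$ exceeds $R_1(X)$, do a {\bf step}:
\item \tab Add a token to a page $p\in P\setminus\{r\}$, chosen with probability proportional to\\
\tab $(x_p+1)\min(s_p,D)/w_c$, where $c$ is the block of $p$.
\item \tab If $c$ now has $N$ tokens, {\bf purge} it: delete its tokens, and delete its pages other than $r$ from $P$.
\item Each copy caches $P$, minus $\pre(p)$ for each page $p$ on which it holds a token.
}

A request causes at most $N$ steps for each block that meets the pool.

\begin{theorem}[\bf correctness of Alg.~2]\label{thm:block}
For \prob{Block-Aware Caching} with eviction costs, Alg.~2 is $O(\log k)$-competitive.
\end{theorem}
\begin{proof}
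The requested page is last in its block and has no tokens, so every copy caches it. By Lemma~\ref{lem:round}(a), each cache has size at most $\size(P)-R_1(X)\le k$. Also $R_1(X)\le\size(P)/4$. So $\size(P)\le4k/3$ after each request is served, and $|P|\le\size(P)\le N$ always. Let $A$ be the total price of the tokens added in Line 4.

\medskip\noindent{\bf Claim 1.} {\em The average cost of the copies is at most $102A/N$.}

\smallskip\noindent
Let $I$ be the total price of all tokens inserted. Line 2 inserts at most half of what it deletes, so $I\le A+I/2$, that is, $I\le2A$.

The prefix associated with a token never grows. So a copy evicts from a block only at a time when the block is purged or the copy is handed a token of that block. Over all copies, evictions of the first kind cost at most $I$. By Lemma~\ref{lem:round}(b), those of the second kind cost at most $50I$. This proves the claim.

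\medskip\noindent{\bf Claim 2.} {\em $E[A]\le24N\ln(N(N+1))\cdot\opt$.}

\smallskip\noindent
At each time, let $\opt$ act between Lines 2 and 3. Call a pool page {\em stale} if $\opt$ has evicted from its block at a time strictly after the page's last request. The stale pages of block $c$, if any, form a prefix $\pre(p_c)$. Summing over the blocks that have stale pages, define
\[\Phi~=~\sum_c w_c\ln\frac{(N+1)\,s_{p_c}}{x_{p_c}+1}.\]
Each term lies between 0 and $w_c\ln(N(N+1))$. So the evictions of $\opt$ increase $\Phi$ by at most $\ln(N(N+1))\cdot\opt$ in total.

A purge removes the term of its block, since the requested page is not stale. Line 2 removes a term or replaces $p_c$ by its heir. If the size is unchanged, the token count does not fall. Otherwise the size falls by a factor of at least two, while the token count plus one falls by a factor of at most two. So neither purges nor Line 2 increase $\Phi$.

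Now consider a step. The pool pages missing from the cache of $\opt$ are stale and have total size at least $D$. Since $s_p\ge\size(\pre(p))/2$, we get $\sum_c\min(s_{p_c},D)\ge D/2$. By Observation~\ref{obs:R}(d),
\[\textstyle\sum_p(x_p+1)\min(s_p,D)~\le~5ND+|P|D~\le~6ND.\]
No $p_c$ is the requested page. So Lemma~\ref{lem:step} applies with $u_p=x_p+1$, with $y_p=1$ on the pages $p_c$ and $y_p=0$ elsewhere, and with $\alpha=12N$. This proves the claim.

\medskip
Together, the two claims give expected cost $O(\log N)\cdot\opt$.
\end{proof}

\section*{Appendix}

\paragraph{Definition~\ref{def:rbm} and the usual formulation.}
In the usual formulation with buffer size $k+1$, the algorithm outputs a permutation of the input. The $i$th output must be one of the first $i+k$ input items, and an online algorithm must choose it having seen only those items. Each maximal stretch of outputs of color $c$ costs $w_c$.

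Given an online algorithm for Definition~\ref{def:rbm}, output the items in the order in which they leave its buffer. At least $i$ items have left by the end of time $i+k$, or after the final switches if $i+k>T$. So this is a valid online algorithm in the usual formulation. Each maximal stretch needs its own switch, so the cost does not increase.

Conversely, take any valid permutation. For each $i$ in turn, at time $i+k$ (or after time $T$, if $i+k>T$), switch to the color of the $i$th output unless it is already the current color. The first $i$ outputs have then left the buffer. So this solution is feasible for Definition~\ref{def:rbm}, and it has the same cost as the permutation.

Thus the two optima are equal, and Theorem~\ref{thm:rbm} holds in the usual formulation. \hfill$\qed$

\end{document}
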